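# Sharp asymptotics of Tian–Yau metrics, and a closed formula on the complement of a plane cubic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the full expansion in the scale $e^{-\mu\sqrt{-\log|S|^2}}$ of a Tian–Yau metric near the divisor $\{S=0\}$, in every dimension. Its leading rate is given by the first eigenvalue of the divisor, and it determines the metric up to $O(|S|^{1-\varepsilon})$. For Ricci-flat surfaces the expansion never vanishes, so the power-law decay asserted by Santoro is false. For the complement of a smooth plane cubic we compute every coefficient: they are the genus-zero Gromov–Witten invariants of local $\mathbb P^2$.

## 1. Introduction

### Setting

Let $X$ be a compact Kähler manifold of dimension $n\ge2$. Let $D=\{S=0\}$ be a smooth connected divisor with ample normal bundle $L$, and put $M=X\setminus D$. Fix a volume form $\mathrm{vol}$ on $M$ such that $|S|^2\,\mathrm{vol}$ is smooth and positive on $X$. This amounts to prescribing the Ricci form.

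By Yau's theorem we can choose the Hermitian metric $|\cdot|$, with curvature $\omega_D>0$ on $D$, and rescale $\mathrm{vol}$, so that $\omega_0^n/\mathrm{vol}\to1$ at $D$. Here
$$t=-\log|S|^2,\qquad s=\sqrt t,\qquad \omega_0=\tfrac n{n+1}\,i\partial\bar\partial\, t^{1+1/n}.$$

A **Tian–Yau end** is a Kähler form $\omega=\omega_0+i\partial\bar\partial u$ on a punctured neighbourhood of $D$ such that
$$\omega^n=\mathrm{vol},\qquad u\text{ is bounded},\qquad C^{-1}\omega_0\le\omega\le C\omega_0 .$$
A **Tian–Yau metric** is a Kähler metric on $M$ with volume form $\mathrm{vol}$ and such an end. Tian and Yau [TY] construct one when $D$ is ample, for a suitable constant multiple of $|\cdot|$. Their metric has a global potential $\varphi$, equal to $\frac n{n+1}t^{1+1/n}+u$ near $D$.

### Previous results

The best established estimate I know is due to Hein [He, Prop. 2.9] and Hein–Sun–Viaclovsky–Zhang [HSVZ1, §3]. Up to a constant, $u=O(e^{-\delta s})$ with all derivatives, for some unspecified $\delta>0$. This is still the form used in [LLV, Thm. 2.1]. The polynomial asymptotics of [Ch, MZ] concern other Kähler classes and do not see exponentially small terms. For negative Kähler–Einstein metrics on complex hyperbolic cusps, Fu–Hein–Jiang [FHJ] found a sharp rate given by a first eigenvalue.

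Santoro [Sa, Thm. 1.2] asserts that, for every $\varepsilon>0$, the potential is within $O(|S|^\varepsilon)$ of an explicit expression in $S$, $\bar S$ and $t$. This would imply $u=O(|S|^c)$ for some $c>0$. Theorem B shows that this fails on every del Pezzo surface. (The proof in [Sa] requires a barrier $\operatorname{Re}(S^{m+2}\bar S^{-1}\theta)$ to be positive, but its leading term has mean zero on circles around $D$.) We replace that statement by a sharp one.

### Notation

Identify the end with $(s_0,\infty)\times Y$, where $Y$ is the unit circle bundle of $L$ (see §2). Unless stated otherwise, derivatives and norms refer to a circle-invariant product metric $ds^2+g_Y$. A tensor is *tame* if each of its derivatives grows at most polynomially in $s$. We write:

* $v\in\mathcal S_m$ if $v$ and all its derivatives are $O(e^{-(m-\varepsilon)s})$ for every $\varepsilon>0$, and $\mathcal S_\infty=\bigcap_m\mathcal S_m$;
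* $v\in\mathcal N_m$ if $v$ and all its derivatives are $O(|S|^{m-\varepsilon})$ for every $\varepsilon>0$, and $\mathcal N=\mathcal N_1$.

Measuring with $\omega_0$ gives the same classes.

Let $\mathcal A_\mu$ be the space of germs at infinity of circle-invariant functions $v$ with a termwise differentiable expansion
$$e^{\mu s}v\sim\sum_{\alpha,l} A_{\alpha,l}\,s^\alpha(\log s)^l,\qquad A_{\alpha,l}\in C^\infty(D).$$
Here $\alpha\in\frac1{2n}\mathbb Z$ is bounded above, and finitely many $l\ge0$ occur for each $\alpha$.

Let $\lambda_1<\lambda_2<\cdots$ be the positive eigenvalues of $\square=-\operatorname{tr}_{\omega_D}i\partial\bar\partial$ on $D$, with real eigenspaces $\mathcal E_j$. Put
$$\mu_j=2\sqrt{\lambda_j/n},\qquad \kappa_j(s)=s^{1/n}K_{1/n}(\mu_js)\asymp s^{\frac1n-\frac12}e^{-\mu_js},$$
where $K$ is the modified Bessel function. Let $\Gamma$ be the discrete additive semigroup generated by the $\mu_j$.

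### New results

**Theorem A.** *For any Tian–Yau end, $u$ tends to a constant, which we normalize to be $0$.*

1. *There are $a_j\in\mathcal E_j$ and $u_\mu\in\mathcal A_\mu$ such that*
$$u-\sum_{\mu\in\Gamma,\ \mu<m}u_\mu\in\mathcal S_m\qquad\text{for every }m>0.$$
*The $u_\mu$ are computed from the $a_j$ by the recursion (8), which depends only on $(D,\omega_D)$. The first term is $a_1\kappa_1$. In particular*
$$|\omega-\omega_0|_{\omega_0}=O\big(s^{-\frac12-\frac1n}e^{-\mu_1s}\big),$$
*and this order is attained if $a_1\ne0$.*
2. *The potentials of two ends with the same $(a_j)$ differ by an element of $\mathcal N$.*
3. *For every integer $m\geq1$, the part of $u$ with circle frequencies $|k|\ge m$ lies in $\mathcal N_m$.*
4. *Every finite list $(a_1,\dots,a_j)$ occurs for a Tian–Yau end with the same volume form. If $M$ carries a Tian–Yau metric, the list also occurs for a Tian–Yau metric whose volume form is changed only on a compact subset of $M$.*

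Now let $n=2$, $D\in|-K_X|$ and $b=D^2$, and let $\omega$ be a Ricci-flat Tian–Yau metric. Write $D=\mathbb R^2/\Lambda$, with holomorphic coordinate $x_1+ix_2$ and $\omega_D=dx_1\wedge dx_2$. The area of $D$ is $2\pi b$. Put $\Lambda^*=\{\xi:\xi\cdot\Lambda\subset2\pi\mathbb Z\}$. The $\mu_j$ are the lengths of its nonzero vectors.

Let $\bar u$ be the circle average of $u$, and put $\bar\varphi=\frac23t^{3/2}+\bar u$. Its Legendre transform in $t$ is
$$\psi(z,x)=zt-\bar\varphi(t,x),\qquad z=\partial_t\bar\varphi .$$

**Theorem B.** *There is an asymptotic expansion*
$$\psi\sim\frac{z^3}3+\sum_{\xi\in\Lambda^*\setminus0}c_\xi\,e^{-|\xi|z-i\xi\cdot x}.\tag{1}$$
*For every primitive $\xi$, some $c_{m\xi}$ is nonzero. With $\mu_*=\min\{|\xi|:c_\xi\ne0\}$,*
$$\sup_{s=R}|u|\asymp e^{-\mu_*R},\qquad \sup_{s=R}|\omega-\omega_0|_{\omega_0}\asymp R^{-1}e^{-\mu_*R}.$$
*Thus neither $u$ nor $\omega-\omega_0$ is $O(|S|^c)$ for any $c>0$. If $X$ is the one-point blow-up $\mathbb F_1$ of $\mathbb P^2$, then $c_\xi\ne0$ for every primitive $\xi$, so $\mu_*=\mu_1$.*

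Define rational numbers $N_d$ by
$$F(y)=\sum_{d\ge0}\frac{(3d)!}{d!^3}(-y)^d,\qquad p=y\exp\sum_{d\ge1}\frac{(3d)!}{d\cdot d!^3}(-y)^d,$$
$$\frac1{(1+27y)F(y)^3}=1-3\sum_{d\ge1}d^3N_d\,p^d.\tag{2}$$
So $N_1=3$, $N_2=-\frac{45}8$ and $N_3=\frac{244}9$. By local mirror symmetry [CKYZ], these are the genus-zero Gromov–Witten invariants of $K_{\mathbb P^2}$. Our proof uses only (2).

**Theorem C.** *Let $D\subset\mathbb P^2$ be any smooth cubic, with origin at a flex. Let $i\partial\bar\partial\varphi$ be the Ricci-flat metric of Tian and Yau. The series*
$$\psi_{GW}=\frac{z^3}3+\frac19\sum_{\xi\in\Lambda^*\ \mathrm{primitive}}\frac1{|\xi|^3}\sum_{d\ge1}N_d\,e^{-3d|\xi|z}\cos(3d\,\xi\cdot x)$$
*converges for large $z$. Its Legendre transform $\varphi_{GW}$ is an exactly Ricci-flat potential on a punctured neighbourhood of the zero section of $L$. For every $\varepsilon>0$,*
$$\varphi=\varphi_{GW}+O(|S|^{1-\varepsilon})$$
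*with all derivatives. In particular $\mu_*=3\mu_1$.*

For $n\ge3$ I do not determine which $a_j$ are nonzero for the global Ricci-flat metric. Sharpness in those dimensions is in the sense of Theorem A(4).

**Credit for ideas.** Separation of variables on the model comes from [HSVZ1, SZ]. That hyperkähler rotation produces elliptic fibrations is due to [CJL, HSVZ2]. We redo the construction by the harmonic function method of [HSVZ2], because we need an error in $\mathcal N$. Instanton sums like the one in Theorem C are expected in physics [HV, ABL].

## 2. The model and initial decay

Choose a tubular neighbourhood map from $L$ to $X$ that induces the identity on the normal bundle and has a holomorphic Taylor series on each fibre. Demailly's modified exponential map [De, §2] provides one. Let $(z',z_n)$ be local holomorphic coordinates with $D=\{z_n=0\}$. Then $(z',\log z_n)$ differ from the corresponding coordinates on $L$ by smooth functions vanishing on $D$. The same holds for $t$, and from now on $t$ denotes the function on $L$.

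Let $\omega_C=\frac n{n+1}i\partial\bar\partial t^{1+1/n}$ be the Calabi metric on $L$. Put $\vartheta=\operatorname{Im}\partial t$, so that $d\vartheta=\omega_D$. Let $\partial_\theta$ generate the circle action, with $\vartheta(\partial_\theta)=1$. Then
$$\omega_C=t^{1/n}\Big(\omega_D+\frac1{nt}\,dt\wedge\vartheta\Big),\qquad \omega_0-\omega_C\in\mathcal N .$$
Let $\square$ also denote the horizontal Laplacian on $Y$. Taking the trace in the fibre and horizontal directions gives
$$t^{1/n}\operatorname{tr}_{\omega_C}i\partial\bar\partial v=nt\big(v_{tt}+\tfrac14v_{\theta\theta}\big)+(n-1)v_t-\square v .$$
Therefore
$$\mathcal M(v):=\frac4nt^{1/n}\Big(\frac{(\omega_C+i\partial\bar\partial v)^n}{\omega_C^n}-1\Big)=Pv+\sum_{l=2}^n\mathcal M_l(v,\dots,v),$$
$$P=\partial_s^2+\frac{1-2/n}s\,\partial_s+s^2\partial_\theta^2-\frac4n\square .$$
Each $\mathcal M_l$ is multilinear in first and second derivatives. Its coefficients are sums of powers of $s^{1/n}$ times invariant tensors on $Y$.

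The equation $\omega^n=\mathrm{vol}$ on $X$ takes the form $\mathcal M_X(u)=0$. Here $\mathcal M_X-\mathcal M$ is a polynomial in first and second derivatives, with coefficients in $\mathcal N$.

*The potential $u$ is tame.* Near a point with $s=R$, use the coordinates $(z',R^{-1}\log z_n)$ on a local cover. On a ball of fixed radius, $R^{-2/n}\omega_0$ is uniformly equivalent to the Euclidean metric and has bounded derivatives. The function $R^{-2/n}u$ is bounded and solves a Monge–Ampère equation with a two-sided metric bound. The interior Calabi and Schauder estimates bound all its derivatives. Hence $u$ is tame, and $\mathcal M(u)\in\mathcal N$.

We repeatedly use **interpolation**: a tame tensor lies in $\mathcal S_m$ or $\mathcal N_m$ as soon as its $L^2$ norms on the slabs $\{R<s<R+1\}$ have the corresponding decay. This follows from $\|v\|_{C^k}\le C\|v\|_{L^2}^{1-\varepsilon}\|v\|_{C^{N}}^{\varepsilon}$, with $N=N(k,\varepsilon)$.

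The next lemma is Hein's energy argument. Put $\rho=t^{1/n}$.

**Lemma 1.** *Let $T$ be a closed $(n-1,n-1)$-form on the end of $M$, uniformly equivalent to $\omega_0^{n-1}$. Let $v$ be real and tame, with $i\partial\bar\partial v\wedge T\in\mathcal N$ and $\int v^2\rho^{-2}\,d\rho\,dY<\infty$. Then $v-c\in\mathcal S_\delta$ for some constant $c$ and some $\delta>0$.*

*Proof.* We have $|d\rho|^2_{\omega_0}\mathrm{vol}\asymp d\rho\,dY$. So for a cutoff $\chi$ and any constant $c$,
$$\int|d\chi(\rho/A)|_{\omega_0}^2(v-c)^2\,\mathrm{vol}\to0\qquad(A\to\infty).$$
We may therefore test the equation against $\chi_R^2(v-c)$, where $\chi_R$ rises from $0$ to $1$ on the slab $\Sigma_R=\{R<s<R+1\}$. This shows that $e(R)=\int_{s>R}|dv|_{\omega_0}^2\mathrm{vol}$ is finite. Taking $c$ to be the mean of $v$ on $\Sigma_R$, we get
$$e(R+1)\le CR^{-2/n}\int_{\Sigma_R}(v-c)^2\,\mathrm{vol}+Ce^{-R}.$$
On $\Sigma_R$ we have $\mathrm{vol}\asymp R\,ds\,dY$ and $|dv|^2_{\omega_0}\ge C^{-1}R^{-2/n}|dv|^2$. The Poincaré inequality of the product slab gives
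$$e(R+1)\le C\big(e(R)-e(R+1)\big)+Ce^{-R}.$$
So $e(R)$ decays exponentially, and interpolation gives $dv\in\mathcal S_\delta$. ∎

Take $T=\sum_j\omega^j\wedge\omega_0^{n-1-j}$. After subtracting a constant, $u\in\mathcal S_\delta$.

## 3. Linear estimates

Write $v=s^{1/n-1/2}y$, and let $\tilde P$ be the conjugated operator acting on $y$. The operators $\square$ and $\partial_\theta$ commute, and $\square-\partial_\theta^2$ is elliptic on $Y$. On a joint eigenspace where $\frac4n\square=\nu^2$ and $\partial_\theta=ik$,
$$\tilde Py=y''-Hy,\qquad H=\nu^2+k^2s^2-\Big(\frac14-\frac1{n^2}\Big)s^{-2}.$$
If $k=0$, then $\nu\in\{0,\mu_1,\mu_2,\dots\}$. For a real Lipschitz weight $\phi$ and $W=e^\phi y$, integration by parts gives
$$-\operatorname{Re}\int\overline W\,e^\phi\tilde Py=\int|W'|^2+(H-\phi'^2)|W|^2.\tag{3}$$
Below, $\|\cdot\|$ is the $L^2$ norm.

**Lemma 2.** *Let $m>0$.*

*(a) For large $s_0$, the operator $P$ has a circle-equivariant right inverse $G_m$ on $\{s>s_0\}$ such that*
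$$\|s^{N-2}e^{ms}G_mf\|\le C_N\|s^Ne^{ms}f\|\qquad\text{for all }N\ge2.$$

*(b) If $v\in\mathcal S_\delta$ for some $\delta>0$ and $Pv\in\mathcal S_m$, then $v-\sum_{\mu_j<m}a_j\kappa_j\in\mathcal S_m$ for unique $a_j\in\mathcal E_j$.*

*(c) $P:\mathcal A_m\to\mathcal A_m$ is surjective.*

*Proof.* (a) Call a mode *low* if $k=0$ and $\nu\le m$, and *high* otherwise. For large $s_0$, all high modes satisfy $H\ge m^2+2c$, with one $c>0$. On them, take the solution in $H^1_0$. Apply (3) with
$$\phi=\min\{ms+N\log(s+C_N),\,A\},$$
where $C_N$ is so large that $\phi'^2\le m^2+c$. This gives $c\|e^\phi y\|\le\|e^\phi\tilde Py\|$. Let $A\to\infty$.

There are finitely many low modes. Their homogeneous solutions are $\sqrt s\,K_{1/n}(\nu s)$ and $\sqrt s\,I_{1/n}(\nu s)$, or $s^{1/2\pm1/n}$ if $\nu=0$. Variation of constants from infinity gives
$$|y(s)|\le C\int_s^\infty e^{m(r-s)}|\tilde Py(r)|\,dr.$$
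Cauchy–Schwarz then gives the estimate.

(b) Take $m'<m$ close to $m$. The function $v-G_{m'}Pv$ is annihilated by $P$ and decays exponentially in $L^2$. So its low part is $\sum_{\mu_j<m}a_j\kappa_j$. Its high part, cut off near $s_0$, is the $H_0^1$ solution for a compactly supported right side. It therefore lies in $e^{-m's}L^2$. Let $m'\to m$ and interpolate.

(c) On invariant functions, with $c=1-2/n$,
$$e^{ms}Pe^{-ms}=\big(m^2-\tfrac4n\square\big)-m\big(2\partial_s+\tfrac cs\big)+\big(\partial_s^2+\tfrac cs\partial_s\big).$$
Consider a right side $A\,s^\alpha(\log s)^l$. If $A$ is orthogonal to the kernel of the first operator, invert that operator. If $A$ lies in the kernel, invert the second operator, using $A\,s^{\alpha+1}$ times a polynomial in $\log s$. In both cases the error has order $\alpha-1$.

Iteration and Borel's lemma leave an error $e^{-ms}O(s^{-\infty})$. Remove it using $G_m$ and elliptic estimates on $\mathbb R\times D$. ∎

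The next lemma passes from the scale $e^{-ms}$ to powers of $|S|=e^{-s^2/2}$. Let $\Pi_m$ be the projection onto circle frequencies $|k|\ge m$.

**Lemma 3.** *Let $E$ be a second-order operator with coefficients in $\mathcal S_\delta$, $\delta>0$, and let $m\geq 1$ be an integer. Suppose $v\in\mathcal S_\infty$ and $(P+E)v\in\mathcal N_m$. If $m\ge2$, suppose also $v=\Pi_mv$. Then $v\in\mathcal N_m$.*

*Proof.* Fix $0<\alpha<m$. For $R\ge s_0$, define $\phi=\phi_R$ by
$$\phi(0)=0,\qquad\phi'=\frac{\alpha sR}{s+R}.$$
If $s_0$ is large, then on $\{s\ge s_0\}$, uniformly in $R$,
$$1\le\phi'\le\alpha s,\qquad s^{-2}\le\phi''\le\alpha,\qquad0\le\phi''''\le6\phi''/s^2 .$$
Let $y$ have compact support in $\{s>s_0\}$, with $y=\Pi_my$ if $m\geq2$. Put $W=e^\phi y$ and $f=e^\phi\tilde Py$. We claim that
$$\|W/s\|\le\|f\|.\tag{4}$$

It suffices to treat one mode. If $k\ne0$, then $H-\phi'^2\ge(m^2-\alpha^2)s^2-1\ge1$, and (3) gives (4).

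If $k=0$, write $f=f_1+f_2$, where
$$f_1=W''+(\phi'^2-H)W,\qquad f_2=-2\phi'W'-\phi''W.$$
Then
$$\|f\|^2\ge2\operatorname{Re}\langle f_1,f_2\rangle=\int4\phi''|W'|^2+\big(4\phi'^2\phi''-2\phi'H'-\phi''''\big)|W|^2 .$$
Since $0\le H'\le s^{-3}/2$, the last coefficient is at least $s^{-2}$. This proves (4).

Next we recover two derivatives. Put $H_0=\nu^2+k^2s^2$. For compactly supported $Z$,
$$\|Z''-H_0Z\|^2=\|Z''\|^2+2\|H_0^{1/2}Z'\|^2+\int(H_0^2-2k^2)|Z|^2 .$$
For $s\ge2$ we have $2k^2\le H_0^2/2$ and $H_0\ge\nu^2+k^2$. Summing over modes gives
$$\|Z\|_{H^2}\le C\big(\|\tilde PZ\|+\|Z\|\big).\tag{5}$$
Take $Z=s^{-3}W$. Commuting $\tilde P$ with $s^{-3}e^\phi$, and integrating by parts, we obtain
$$\|\tilde PZ\|\le\|f\|+C\big(\|sZ'\|+\|s^2Z\|\big),\qquad\|sZ'\|^2\le\|Z''\|\,\|s^2Z\|+\|Z\|^2.\tag{6}$$
Estimates (4)–(6) give $\|Z\|_{H^2}\le C\|f\|$. Hence
$$\sum_{j\le2}\|s^{-5}e^\phi\nabla^jy\|\le C\|e^\phi\tilde Py\|,\tag{7}$$
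with $C$ independent of $R$ and of large $s_0$.

The coefficients of $E$ decay exponentially. After enlarging $s_0$, (7) therefore also holds with $\tilde P$ replaced by the conjugate of $P+E$.

Since $\phi_R\le\alpha Rs$ and $v\in\mathcal S_\infty$, the estimate applies to $y=\chi s^{1/2-1/n}v$, where $\chi$ cuts off near $s_0$. As $R\to\infty$ we have $\phi_R\uparrow\alpha s^2/2$, and the right side stays bounded. Thus $s^{-5}e^{\alpha s^2/2}y\in L^2$. Let $\alpha\to m$ and interpolate. ∎

## 4. Proof of Theorem A

**(1)** By Lemma 2(c), fix linear right inverses $R_\mu$ of $P$ on $\mathcal A_\mu$. Given $(a_j)$, define
$$u_\mu=u_\mu^0+\begin{cases}a_j\kappa_j&\text{if }\mu=\mu_j,\\0&\text{otherwise,}\end{cases}\qquad u^0_\mu=-R_\mu\sum_{l=2}^n\ \sum_{\substack{\nu_1+\dots+\nu_l=\mu\\ \nu_i\in\Gamma}}\mathcal M_l(u_{\nu_1},\dots,u_{\nu_l}).\tag{8}$$
The sums are finite and lie in $\mathcal A_\mu$. We choose the $a_j$ inductively so that
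$$r_\mu:=u-\sum_{\nu<\mu}u_\nu\in\mathcal S_\mu\qquad(\mu\in\Gamma).$$

If $u\in\mathcal S_\delta$, then $Pu\in\mathcal S_{2\delta}$, so $u\in\mathcal S_{\min(2\delta,\mu_1)}$ by Lemma 2(b). Iterating gives $u\in\mathcal S_{\mu_1}$, which starts the induction.

Let $\mu^+\le\mu+\mu_1$ be the successor of $\mu$ in $\Gamma$. In $\mathcal M(u)\in\mathcal N$, every nonlinear term containing $r_\mu$ lies in $\mathcal S_{\mu+\mu_1}$. Hence $P(r_\mu-u_\mu^0)\in\mathcal S_{\mu^+}$.

By Lemma 2(b), $r_\mu-u_\mu^0$ is a sum of terms $a_j'\kappa_j$ with $\mu_j\le\mu$, modulo $\mathcal S_{\mu^+}$. Since it lies in $\mathcal S_\mu$, only $\mu_j=\mu$ can occur. This defines $a_j$ and completes the induction.

The metric estimate follows by differentiating $a_1\kappa_1$. If $a_1\ne0$, the component of $\omega-\omega_0$ in the fibre direction has the stated order.

**(2)** If $u$ and $u'$ have the same coefficients, then $v=u-u'\in\mathcal S_\infty$. Also $\mathcal M(u)-\mathcal M(u')=(P+E)v\in\mathcal N$, where $E$ has coefficients in $\mathcal S_{\mu_1}$. Apply Lemma 3.

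**(3)** By part (1), $\partial_\theta u\in\mathcal S_\infty$. Differentiate $\mathcal M(u)\in\mathcal N$ in $\theta$ and apply Lemma 3. This gives $\partial_\theta u\in\mathcal N$, so $\Pi_1u=u-\bar u\in\mathcal N$.

Let $\mathcal R$ be the set of tame functions $v$ with $\Pi_kv\in\mathcal N_k$ for all $k\geq1$. It is a ring, closed under invariant differentiation, and it contains all invariant tame functions. By Taylor's theorem it contains all functions smooth across $D$, and all smooth functions of elements of $\mathcal R\cap\mathcal N$. By our choice of tubular neighbourhood, the coefficients of $\mathcal M_X$ in invariant frames lie in $\mathcal R$.

Suppose $\Pi_ku\in\mathcal N_k$ for $k\le m$, and put $v=\Pi_{m+1}u$. Then $v\in\mathcal N_m$ and $u-v\in\mathcal R$. Let $P+E$ be the linearization of $\mathcal M$ at $\bar u$. It commutes with the circle action, and
$$0=\mathcal M_X(u)\equiv\mathcal M_X(u-v)+(P+E)v\pmod{\mathcal N_{m+1}}.$$
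Since $\mathcal M_X(u-v)\in\mathcal R$, applying $\Pi_{m+1}$ gives $(P+E)v\in\mathcal N_{m+1}$. Lemma 3 gives $v\in\mathcal N_{m+1}$.

**(4)** It suffices to change $a_j$ by an arbitrary $a\in\mathcal E_j$ while keeping $a_1,\dots,a_{j-1}$ fixed.

Write $\mathcal M_X(u+v)=Pv+N(v)$. The differential polynomial $N$ has tame coefficients and no constant term. Its linear part has coefficients in $\mathcal S_{\mu_1}$. Put $m=\mu_j+\mu_1/3$ and $m'=\mu_j+2\mu_1/3$.

Schauder estimates in the charts of §2 lose only powers of $s$. So Lemma 2(a) shows that $G_m$ is bounded from $e^{-m's}C^{0,1/2}$ to $e^{-ms}C^{2,1/2}(\{s\ge s_0+1\})$. On the unit ball of the latter space consider
$$h\longmapsto-G_m\big(\chi_R\,N(a\kappa_j+h)\big),$$
with $\chi_R$ as in Lemma 1. Since $m'<\mu_j+\mu_1$, both the size and the Lipschitz constant of this map tend to $0$ as $R\to\infty$. So it has a fixed point $h$.

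With $v=a\kappa_j+h$, the potential $u+v$ defines the required end on $\{s>R+1\}$. It is smooth by elliptic regularity.

If $\omega$ is defined on $M$, then $\omega+i\partial\bar\partial(\chi_{R'}v)$ is Kähler on $M$ for large $R'$. Its volume form equals $\mathrm{vol}$ outside a compact set. ∎

## 5. Surfaces: the coefficients are periods

Assume the setting of Theorem B.

### The Legendre transform

We have $z=s+\bar u_t$, so $z-s\in\mathcal S_{\mu_1}$. We may therefore use $z$ in place of $s$ in all our function classes. Also
$$\bar u=-\big(\psi-\tfrac13z^3\big)-\tfrac13(z-s)^2(z+2s).\tag{9}$$
Put
$$V=\tfrac12\psi_{zz},\qquad\Theta=\vartheta-\tfrac12(\psi_{zx_1}dx_2-\psi_{zx_2}dx_1).$$
Using $\psi_z=t$ and $\psi_{x_i}=-\bar\varphi_{x_i}$, we find on $L$
$$i\partial\bar\partial\bar\varphi=d\big(z\vartheta-\tfrac12(\psi_{x_1}dx_2-\psi_{x_2}dx_1)\big)=dz\wedge\Theta+\big(z-\tfrac12\Delta_x\psi\big)\,dx_1\wedge dx_2,$$
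$$\Omega_C:=\partial t\wedge(dx_1+i\,dx_2)=(V\,dz+i\Theta)\wedge(dx_1+i\,dx_2),$$
$$\omega_C^2=\tfrac12\Omega_C\wedge\bar\Omega_C=2V\,dz\wedge\Theta\wedge dx_1\wedge dx_2 .$$
Thus, for invariant potentials, $\mathcal M=0$ is equivalent to the linear equation
$$\psi_{zz}+\Delta_x\psi=2z.\tag{10}$$
This is the Gibbons–Hawking ansatz.

Since $u-\bar u\in\mathcal N$, our $\psi$ satisfies (10) modulo $\mathcal N$. For $n=2$, the operator $P$ acts on invariant functions as $\partial_s^2+\Delta_x$. So Lemma 2(b), applied to $\psi-z^3/3$ in the variable $z$, gives the expansion (1).

Suppose $\mu_*<\infty$. Then $s^2=\psi_z$ gives $s-z\in\mathcal S_{\mu_*}$, and (9) yields
$$u+e^{-\mu_*s}\sum_{|\xi|=\mu_*}c_\xi e^{-i\xi\cdot x}\in\mathcal S_{m}\qquad\text{for some }m>\mu_*.$$
The two-sided estimates of Theorem B follow. It remains to prove the nonvanishing statements.

### An elliptic fibration for each direction

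Fix a primitive $\xi\in\Lambda^*$, and rotate coordinates so that $\xi\cdot x=|\xi|x_1$. The curves $x_1=\text{const}$ are closed geodesics of length $\ell=b|\xi|$. Let $B\subset Y$ be a closed lift of the geodesic $x_1=0$, oriented by $x_2$, and put
$$\sigma=\exp\Big(-i\int_B\vartheta\Big).$$
Up to inversion, $\sigma$ is the holonomy of $L$ along this geodesic.

Normalize the holomorphic volume form $\Omega$ of $M$, which has a simple pole on $D$, so that $\Omega-\Omega_C\in\mathcal N$. Then $(\omega,\operatorname{Re}\Omega,\operatorname{Im}\Omega)$ is a hyperkähler triple. Let $J$ be the parallel complex structure with holomorphic volume form
$$\Omega_J=|\xi|\,(\omega-i\operatorname{Im}\Omega).$$
Put $w=|\xi|(z+ix_1)\in\mathbb C/2\pi i\mathbb Z$. The formulas above give
$$\Omega_J\equiv dw\wedge(\Theta-iV\,dx_2)\pmod{\mathcal N}.\tag{11}$$
In particular $\bar\partial_Jw\in\mathcal N$.

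**Proposition 4.** *There is a proper $J$-holomorphic function $U:M\to\mathbb C$ whose fibres for large $|U|$ are smooth elliptic curves. On them, $\Omega_J/dU$ has period lattice $2\pi\varpi(\mathbb Z+\tau\mathbb Z)$. Here $\varpi$ and $q=e^{2\pi i\tau}$ are holomorphic in $1/U$, and $U\varpi\to1$.*

*Define $Q$ by $d\log Q=-\varpi\,dU$ and $UQ\to1$. Then, as convergent series,*
$$q=\sigma\,Q^b\exp\Big(-b|\xi|^3\sum_{m\ge1}m^2c_{m\xi}Q^m\Big).\tag{12}$$

*Proof.* **Step 1: the function $U$.** Let $\chi$ be a cutoff supported on the end and equal to $1$ near infinity. Put $\zeta=\bar\partial_J(\chi e^w)\in\mathcal N$. Then $\bar\partial_J^*\zeta\in\mathcal N$ has integral zero.

Suppose $v$ has finite Dirichlet energy and mean zero on a fixed large compact domain $K$. The Poincaré inequality on $K$ and Hardy's inequality in $\rho$ give
$$\int_K|v|^2+\int_{\rm end}|v|^2\rho^{-2}\,d\rho\,dY\le C\int_M|dv|_\omega^2\,\mathrm{vol}.$$
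The Riesz representation theorem therefore gives a finite-energy solution of $\bar\partial_J^*\bar\partial_Jh=\bar\partial_J^*\zeta$. It is tame by elliptic estimates in the charts of §2.

On functions, $\bar\partial_J^*\bar\partial_J$ is a constant multiple of the Riemannian Laplacian. So Lemma 1, with $T=\omega$, applies to the real and imaginary parts of $h$. After subtracting a constant, $h\in\mathcal S_\delta$.

The function $U=\chi e^w-h$ is harmonic. Hence $\bar\partial_JU=\zeta-\bar\partial_Jh$ is a harmonic $1$-form tending to zero. Since $M$ is Ricci-flat, Bochner's formula and the maximum principle give $\bar\partial_JU=0$. Clearly $U$ is proper, and $\log U-w\in\mathcal S_\delta$.

**Step 2: the fibres.** Call a quantity *small* if it is $O(e^{-cz^2})$ for some $c>0$.

Trivialize $Y$ over finitely many strips $\{x_1\in I\}$ covering $D$. This gives coordinates $(w,x_2,\theta)$. For large $|U|$, the fibre $F_U$ is a graph $w=w(x_2,\theta)$ over a fixed torus, with $w-\log U$ exponentially decaying in every $C^k$.

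Since $w$ is single valued on $F_U$, Stokes' theorem gives $\int_{F_U}dw\wedge d\bar w=0$. That is,
$$\|\partial w\|_{L^2(F_U)}=\|\bar\partial w\|_{L^2(F_U)} .$$
The right side is small. By interpolation on the torus, $w$ is constant on $F_U$ up to a $C^1$-small error.

By (11), $\Theta-iV\,dx_2$ is of type $(1,0)$ up to a small error. On a torus $\{w=\text{const}\}$ through a point of $F_U$, this form is closed and defines a conformal structure. The projection from $F_U$ to that torus is $(1+\text{small})$-quasiconformal. So the two period ratios are at small hyperbolic distance. Their imaginary parts are $O(z)$, and hence
$$q=\exp\Big(-\int_0^\ell V\,dx_2-i\int_{B_w}\Theta\Big)\,(1+\text{small}).\tag{13}$$
Here $B_w$ is a closed lift of the geodesic to that torus, and the first basis cycle is the $\theta$-circle. This cycle is monodromy invariant, so $q$ and $\varpi$ are single-valued holomorphic functions of $U$.

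Since $d\vartheta=dx_1\wedge dx_2$ and $\ell=b|\xi|$, formula (13) gives $q=\sigma e^{-bw}(1+o(1))$.

**Step 3: the coordinate $Q$.** Write $\Omega_J=dU\wedge\eta$. Let $T'$ be the lift of $\partial_\theta$ to the graph $F_U$. Then $T'-\partial_\theta$ is small, and $\varpi$ is the average of $\eta(T')$ over a $\theta$-circle. Contracting (11) with $T'$ gives
$$dw=\eta(T')\,dU+\text{small}.$$
Let $\langle w\rangle$ be the average of $w$ over the circle $\{x_2=0\}\subset F_U$. Along a ray $\arg U=\text{const}$ we obtain
$$\frac{d\langle w\rangle}{d\log U}=U\varpi+\text{small}.$$
The left side tends to $1$ uniformly. So $U\varpi\to1$, and $Q$ is well defined and holomorphic in $1/U$.

Along each ray, $\langle w\rangle+\log Q$ tends to zero and has small derivative. Integrating from infinity gives $Q=e^{-w}(1+\text{small})$.

**Step 4: comparison.** The function $\log(q/\sigma Q^b)$ is holomorphic at $Q=0$ and vanishes there. By (13) and Step 3, its real part at $Q=e^{-w}$ equals $\ell z-\int_0^\ell V\,dx_2$, up to a small error.

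Integrating (1) in $x_2$ keeps only the frequencies in $\mathbb Z\xi$. Since $c_{-m\xi}=\overline{c_{m\xi}}$,
$$\ell z-\int_0^\ell V\,dx_2\sim-b|\xi|^3\operatorname{Re}\sum_{m\ge1}m^2c_{m\xi}e^{-mw}.$$
Comparing coefficients proves (12). ∎

## 6. Proofs of Theorems B and C

### Weierstrass polynomials

The fibres of $U$ are connected, because they are connected near infinity. The canonical bundle of $(M,J)$ is trivial, so there are no $(-1)$-curves and no multiple fibres.

We use the following standard fact [BHPV, Ch. V; Mi]. Over a small disc, such a fibration has a section and is the minimal resolution of a Weierstrass model with at most rational double points. The form $dU\wedge d\mathsf x/\mathsf y$ generates the canonical bundle of that model.

Consequently the Weierstrass invariants of $(F_U,\Omega_J/dU)$ are entire functions of $U$. With $E_4,E_6$ the normalized Eisenstein series, they are constant multiples of
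$$f_4=E_4(q)\,\varpi^{-4},\qquad f_6=E_6(q)\,\varpi^{-6}.$$
The local models are $\mathsf y^2=\mathsf x^3-3f_4\mathsf x+2f_6$. By Proposition 4, $f_4$ and $f_6$ are monic polynomials of degrees $4$ and $6$, and
$$\Delta:=f_4^3-f_6^2=1728\,\sigma\,U^{12-b}+\text{lower terms}.\tag{14}$$
Combine $j=1728f_4^3/\Delta$ with the classical identity $d\log j=-(E_6/E_4)\,d\log q$ and with (12). This gives
$$1-\sum_{m\ge1}|m\xi|^3c_{m\xi}Q^m=\frac1b\,\frac{d\log q}{d\log Q}=\frac{2f_4f_6'-3f_4'f_6}{b\,\Delta\,\varpi^3}.\tag{15}$$

### Nonvanishing

Suppose $c_{m\xi}=0$ for all $m\geq 1$. By (15), $\varpi^3$ is a rational function of $U$. Then $E_4^3=f_4^3\varpi^{12}$ and $j$ are both rational in $U$, so they satisfy a nontrivial polynomial relation. By analytic continuation it holds on the whole upper half plane.

This is impossible. On a generic $SL_2(\mathbb Z)$-orbit, $j$ is constant, while $E_4^3$ takes the infinitely many values $(c\tau+d)^{12}E_4(\tau)^3$. So some $c_{m\xi}$ is nonzero.

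### Degrees 8 and 9

Translate $U$ so that
$$f_4=R^2+\beta U+\gamma,\qquad R=U^2+\alpha.$$
This does not affect Proposition 4. Suppose $b\ge8$. By (14),
$$r:=f_4^{3/2}-f_6=864\,\sigma\,U^{6-b}(1+O(U^{-1})).$$
So $f_6$ is the polynomial part of $f_4^{3/2}$. The binomial series gives
$$f_6=R^3+\tfrac32R(\beta U+\gamma)+\tfrac38\beta^2,\qquad r=r_1U^{-1}+r_2U^{-2}+r_3U^{-3}+O(U^{-4}),$$
where
$$r_1=\tfrac34\beta\gamma,\qquad r_2=\tfrac38(\gamma^2-\alpha\beta^2),\qquad r_3=-\tfrac34\alpha\beta\gamma-\tfrac1{16}\beta^3.\tag{16}$$

### The surface $\mathbb F_1$

Here $b=8$, so $r_1=0$ and $r_2\ne0$. The group $H_1(M;\mathbb Z)$ is generated by a meridian of $D$. The $(-1)$-curve meets $D$ once, so the meridian bounds and $H_1(M;\mathbb Z)=0$.

Suppose $\beta=0$. Then $\gamma\ne0$, and the Weierstrass equation becomes
$$\mathsf y^2=(\mathsf x-R)(\mathsf x^2+R\mathsf x-2R^2-3\gamma).$$
The second factor equals $-3\gamma$ where $\mathsf x=R$. So $\mathsf x-R$ is locally the square of a meromorphic function, and $\sqrt{\mathsf x-R}$ defines an unramified double cover of each local model.

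This cover is nontrivial on each smooth fibre, since an elliptic curve has no function with a single simple pole. Its class on such a fibre does not depend on the local section, because translations act trivially on cohomology.

We obtain a nonzero global section of $R^1U_*(\mathbb Z/2)$. Since $\mathbb C$ is contractible, the Leray sequence gives $H^1(M;\mathbb Z/2)\ne0$, a contradiction.

Thus $\beta\ne0$. By (16), $\gamma=0$ and $r_3\ne0$. Since $f_4=U^4(1+O(U^{-2}))$ and $q=j^{-1}(1+O(q))$,
$$Q=U^{-1}\big(1+O(U^{-2})\big),\qquad q=\tfrac1{864}U^{-8}\big(r_2+r_3U^{-1}+O(U^{-2})\big).$$
By (12), $-8|\xi|^3c_\xi=r_3/r_2\ne0$. This completes the proof of Theorem B. ∎

### The plane

Here $b=9$, so $r_1=r_2=0$ and $r_3\ne0$. By (16), $\beta\ne0$ and $\alpha=\gamma=0$. Write $\beta=24\epsilon$. Then
$$f_4=U^4+24\epsilon U,\qquad f_6=U^6+36\epsilon U^3+216\epsilon^2,$$
$$\Delta=-1728\epsilon^3(U^3+27\epsilon),\qquad 2f_4f_6'-3f_4'f_6=-9\cdot1728\,\epsilon^3 .$$
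By (14), $\sigma=-\epsilon^3$.

The curve $\mathsf y^2+U\mathsf x\mathsf y-\epsilon\mathsf y=\mathsf x^3$ has standard Weierstrass invariants $(f_4,-f_6)$. By the residue theorem, for large $|U|$ one of its periods is a constant multiple of
$$\frac1{(2\pi i)^2}\int_{|\mathsf x|=|\mathsf y|=1}\frac{d\mathsf x\,d\mathsf y}{\mathsf y^2+U\mathsf x\mathsf y-\epsilon\mathsf y-\mathsf x^3}=\frac{F(y)}U,\qquad y=\epsilon U^{-3}.$$
The equality follows by expanding the integrand in $1/U$.

This period is single valued near infinity, whereas $\tau$ is not. So it is a multiple of $\varpi$, and comparing leading terms gives $\varpi=F(y)/U$. Integrating $d\log Q=-\varpi\,dU$ gives $\epsilon Q^3=p$.

The right side of (15) is now $1/\big((1+27y)F(y)^3\big)$. By (2),
$$c_{3d\xi}=\frac{\epsilon^dN_d}{9|\xi|^3},\qquad c_{m\xi}=0\quad\text{if }3\nmid m.\tag{17}$$
It remains to show that $\epsilon=1$.

*First, $\epsilon^3=1$.* Let $o$ be the flex chosen as origin, so that $L=\mathcal O_D(9o)$. Pullback of functions lifts $x\mapsto-x$ to $\mathcal O_D(o)$. The lift acts by $-1$ on the fibre over $o$, and by $+1$ over the other $2$-torsion points. It preserves the Chern connection of constant curvature.

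The involution exchanges the two halves of our geodesic, each of which joins $o$ to another $2$-torsion point. So the holonomy of $\mathcal O_D(o)$ along the geodesic is $-1$. Hence $\sigma=(-1)^9=-1$, and $\epsilon^3=1$.

*Second, $\epsilon$ is real.* The map $x\mapsto-x$ extends to a linear involution $\iota$ of $\mathbb P^2$ preserving $\Omega\wedge\bar\Omega$. The function $\iota^*\log|S|^2-\log|S|^2$ is smooth on $\mathbb P^2$. On $D$ it is harmonic and odd, hence zero.

Therefore $v=\iota^*\varphi-\varphi$ tends to zero at infinity. It satisfies $i\partial\bar\partial v\wedge(\omega+\iota^*\omega)=0$, so $v=0$ by the maximum principle. Thus $\psi$ is even in $x$ modulo $\mathcal N$, and all $c_\xi$ are real. By (17), $\epsilon$ is real.

So $\epsilon=1$ for every primitive $\xi$, and the expansion (1) is exactly the series $\psi_{GW}$.

By (2), the $N_d$ grow at most exponentially. So this series converges, with all derivatives, for large $z$. It solves (10). Hence $u_{GW}=\varphi_{GW}-\frac23t^{3/2}$ satisfies $\mathcal M(u_{GW})=0$.

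Finally, $\psi-\psi_{GW}\in\mathcal S_\infty$ and $u-\bar u\in\mathcal N$, so $u-u_{GW}\in\mathcal S_\infty$. Moreover
$$\mathcal M(u)-\mathcal M(u_{GW})=(P+E)(u-u_{GW})\in\mathcal N,$$
where $E$ has coefficients in $\mathcal S_{\mu_1}$. Lemma 3 gives $u-u_{GW}\in\mathcal N$. This proves Theorem C. ∎
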